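\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Nb}{\overline N}
\newcommand{\hs}{(\partial B_r)^+}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}

\title{The boundary branching set of the one-phase problem\\ in quasianalytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

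\begin{document}
\maketitle

\begin{abstract}
We study the set where the free boundary of a minimizer of the one-phase Bernoulli functional in $\R^d$ leaves the fixed boundary. Ferreri, Spolaor and Velichkov bounded its Hausdorff dimension by $d-2$ when the fixed boundary is analytic. We show that the exact threshold is quasianalyticity. If the fixed boundary belongs to a quasianalytic Denjoy--Carleman class, then the branching set is $(d-2)$-rectifiable and has locally finite $(d-2)$-dimensional upper Minkowski content. In every other Denjoy--Carleman class it can have positive $\HH^{d-1}$ measure. It follows that the rectifiability and the content bound hold for all minimizers in a generic $C^\infty$ domain. The main step is a propagation of smallness along the fixed boundary, based on a truncated frequency formula whose constants do not depend on the order of truncation.
\end{abstract}
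\noindent{\footnotesize\textbf{AMS-Subject Classification.} 35R35, 35B60, 26E10.}

\tableofcontents

\section{Introduction}
Let $d\ge2$. We write $x=(x',x_d)$, identify $\R^{d-1}$ with $\{x_d=0\}$, and set $B_r'=B_r\cap\R^{d-1}$ and $B_r^+=B_r\cap\{x_d>0\}$. Given a smooth function $\phi:B_1'\to\R$, consider the container
\[
\mathcal A:=\{x\in B_1: x_d>\phi(x')\}.
\]
We are interested in the minimizers of the Alt--Caffarelli functional \cite{AC} whose positivity set is confined to $\mathcal A$, that is, in the functions $u\in H^1(B_1)$ which realize
\begin{equation}\label{e:min}
\min\Big\{\int_{B_1}|\nabla \tilde u|^2+|\{\tilde u>0\}|\ :\ \tilde u\ge0,\ \ \tilde u-u\in H^1_0(B_1),\ \ \{\tilde u>0\}\subset\mathcal A\Big\}.
\end{equation}
Let $\Omega_u:=\{u>0\}$, and let $\mathcal C_1(u):=B_1\cap\partial\Omega_u\cap\partial\mathcal A$ be the contact set. Chang-Lara and Savin \cite[Theorem 1.1]{CLS} proved that, near each point of $\mathcal C_1(u)$, the set $\Omega_u$ is the epigraph of a $C^{1,1/2}$ function $f\ge\phi$. There $u$ is $C^{1,1/2}$ up to $\partial\Omega_u$ and
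\begin{equation}\label{e:EL}
\Delta u=0\ \text{ in }\Omega_u,\qquad |\nabla u|=1\ \text{ on }\partial\Omega_u\cap\mathcal A,\qquad|\nabla u|\ge1\ \text{ on }\mathcal C_1(u).
\end{equation}
The \emph{branching set} $\mathcal B_1(u)$ is the boundary of $\mathcal C_1(u)$ relative to $B_1\cap\partial\mathcal A$. It is contained in the relatively closed set
\[
\mathcal S_1(u):=\{x\in\mathcal C_1(u):|\nabla u(x)|=1\}.
\]

The known estimates on $\mathcal S_1(u)$ concern analytic containers, and hold unless $\mathcal S_1(u)$ fills the fixed boundary. In the plane, $\mathcal S_1(u)$ is locally finite \cite{DSV,FSV2}. In any dimension, Ferreri, Spolaor and Velichkov \cite[Theorem 1.1]{FSV} proved that
\[
\dim_{\HH}\mathcal S_1(u)\le d-2 .
\]
They also observed that no such bound holds for all $\phi\in C^\infty$. Their proof compares $u$ with an exact solution of the Bernoulli problem whose free boundary is $\partial\mathcal A$. By \cite{KN}, this solution exists only when $\partial\mathcal A$ is analytic.

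There is a similar gap in the theory of the linearized problem, the thin-obstacle problem. Focardi and Spadaro proved rectifiability and Minkowski bounds for its free boundary when the obstacle is zero \cite{FS1} or analytic \cite{FS2}; see \cite{AFS} for variable coefficients and some nonlinear energies. For smooth obstacles the results of \cite{FS2} concern the points of finite frequency, and the remaining points can form a large set \cite{FR}. For recent work on the related two-phase problem we refer to \cite{FSV3,TP}.

\medskip
In this paper we find exactly where, between $C^\omega$ and $C^\infty$, the codimension two estimate stops being true. We measure regularity in the usual scale.

\begin{definition}[Denjoy--Carleman classes]
A \emph{weight sequence} is a sequence $M_0=1$, $M_k=m_1\cdots m_k$, with $1\le m_1\le m_2\le\dots$. A smooth function $\phi$ on an open set $U$ belongs to $C^M(U)$ if on each compact subset of $U$ there is a constant $C$ such that
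\[
|\partial^\gamma\phi|\le C^{|\gamma|+1}\,|\gamma|!\,M_{|\gamma|}\qquad\text{for every multi-index }\gamma .
\]
The sequence $M$ is \emph{quasianalytic} if
\begin{equation}\label{e:qa}
\sum_{k\ge1}\frac1{k\,m_k}=+\infty .
\end{equation}
\end{definition}

The choice $m_k=1$ gives the analytic functions. The choice $m_k=\log(k+2)$ gives a quasianalytic class containing nowhere analytic functions. We assume neither stability under differentiation nor any other growth condition on $M$.

We say that $z\in\mathcal S_1(u)$ has \emph{infinite order} if, for every $k$,
\[
\dist(x,\partial\mathcal A)+\big||\nabla u(x)|-1\big|=O(|x-z|^k)\qquad\text{as }x\to z,\ x\in\partial\Omega_u ,
\]
and \emph{finite order} otherwise. Rectifiable will always mean countably $\HH^{d-2}$-rectifiable. We can now state our main theorem.

\begin{theorem}[Structure of the boundary branching set]\label{t:main}
Let $M$ be a quasianalytic weight sequence, let $\phi\in C^M(B_1')$, and let $u$ solve \eqref{e:min}. For each connected component $\Gamma$ of $B_1\cap\partial\mathcal A$, one of the following holds.
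\begin{enumerate}[(a)]
\item $\Gamma\subset\mathcal S_1(u)$, and $\Gamma$ is analytic.
\item The set $\mathcal S_1(u)\cap\Gamma$ is rectifiable, all of its points have finite order, and for every compact $K\subset\Gamma$ there is $C=C(u,\phi,K)$ such that
\begin{equation}\label{e:mink}
\big|\{x\in\R^d:\dist(x,\mathcal S_1(u)\cap K)<s\}\big|\le Cs^2\qquad\text{for every }s\in(0,1).
\end{equation}
\end{enumerate}
In particular, $\mathcal B_1(u)$ is always rectifiable with locally finite $\HH^{d-2}$ measure, and it is locally finite if $d=2$.
\end{theorem}

Thus the hypothesis of \cite[Theorem 1.1]{FSV} is weakened and its conclusion is strengthened. Condition \eqref{e:qa} is also necessary.

\begin{theorem}[Sharpness]\label{t:sharp}
Let $M$ be a weight sequence that is not quasianalytic, and let $K\subset\R^{d-1}$ be any closed set. Then there are $\phi\in C^M(\R^{d-1})$ and a solution $u$ of \eqref{e:min} with
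\[
\mathcal S_1(u)=K\cap B_1'\qquad\text{and}\qquad\mathcal B_1(u)=\partial K\cap B_1',
\]
where $\partial K$ is the boundary of $K$ in $\R^{d-1}$.
\end{theorem}

\begin{remark}
Take for $K$ a nowhere dense subset of $B_1'$ of positive measure. We see that each of the estimates $\HH^{d-1}(\mathcal B_1(u))=0$, $\dim_\HH\mathcal B_1(u)\le d-2$, and local finiteness of $\HH^{d-2}$ on $\mathcal B_1(u)$ holds throughout $C^M$ if and only if $M$ is quasianalytic. The exponent in \eqref{e:mink} is optimal as well, as shown by cylinders over the planar examples of \cite{DSV}; see \cite[Remark 1.2]{FSV}.
\end{remark}

Since every quasianalytic weight sequence is allowed, Theorem \ref{t:main} covers most smooth containers in the sense of Baire.

\begin{corollary}[Generic smooth containers]\label{c:generic}
There is a residual set of functions $\phi\in C^\infty(\overline{B_1'})$ for which alternative (b) holds for every solution of \eqref{e:min} and every component $\Gamma$.
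\end{corollary}

\subsection{Strategy of the proof}

\noindent\textbf{Step 1. An approximate extension of the obstacle.} A hodograph transform turns \eqref{e:EL} into a quasilinear thin-obstacle problem. The exact comparison solution of \cite{FSV} is now only a divergent series. We sum this series with cutoffs, in the manner of the almost analytic and almost harmonic extensions of \cite{Dyn,DV}. The difference $w$ between the solution and this sum satisfies an equation whose right-hand side is $O((\lambda_kx_d)^k)$ for all $k$ at once, where $\lambda_k\simeq m_{k+4}$.

\medskip\noindent\textbf{Step 2. A frequency formula, uniform in the truncation.} We use a truncated frequency, an idea from \cite{CSS}, in the additive form of \cite{FRS}. As in \cite{FSV}, we work with the variations of the nonlinear energy and control the cubic terms by a power of the Dirichlet integral. An interpolation inequality replaces the Whitney decomposition used there. It is essential that our constants do not depend on the order $k$ of the truncation, and that the center need not be a branching point.

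\medskip\noindent\textbf{Step 3. Propagation of smallness.} Step 2 allows us to move a bound $|w|\le2^{-k}$ along the boundary by a distance $\simeq1/\lambda_k$, at the price of replacing $k$ by $\theta k$ for a fixed $\theta\in(0,1)$. Starting from a point of infinite order, the total distance that can be covered is infinite under \eqref{e:qa}. This is related to Bang's proof of the Denjoy--Carleman theorem \cite{Bang}, and to the use of three-ball inequalities for Levinson's theorem in \cite{LP}.

\medskip\noindent\textbf{Step 4. Blow-up and covering.} Near a point of finite order we follow the method of Naber and Valtorta \cite{NV}, adapted to frequency functions in \cite{DMSV,FS1}. We give the argument in full, because those papers do not treat our equation.

\subsection{Quasilinear problems with quasianalytic obstacles}

Theorem \ref{t:main} follows from a local statement of independent interest. Let $F$ be real analytic, with positive definite Hessian, on an open set $\mathcal O\subset\R^d$. Let $\alpha\in(0,1)$, $\phi\in C^\infty(B_1')$, and let $v\in C^{1,\alpha}(\overline{B_1^+})\cap C^2(B_1^+)$ satisfy $\nabla v\in\mathcal O$ and
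\begin{equation}\label{e:v}
\diverg\big(\nabla F(\nabla v)\big)=0\ \text{ in }B_1^+,\qquad (v-\phi)\,F_{p_d}(\nabla v)=0\ \text{ on }B_1'.
\end{equation}
There are no sign conditions, so \eqref{e:v} includes both the thin-obstacle and the Dirichlet problem. Set
\[
\Sigma(v):=\{x\in B_1': v=\phi,\ \ \nabla_{x'}v=\nabla\phi,\ \ F_{p_d}(\nabla v)=0\}.
\]
A point of $\Sigma(v)$ has \emph{infinite order} if the functions $v-\phi$ and $F_{p_d}(\nabla v)$, restricted to $B_1'$, both vanish to infinite order at that point.

\begin{theorem}[Unique continuation for quasianalytic obstacles]\label{t:local}
Let $v$ be as above and let $0\in\Sigma(v)$.
\begin{enumerate}[(i)]
\item If $0$ has finite order, then there are $r,C>0$ such that $\Sigma(v)\cap B_r'$ is rectifiable and, for every $s\in(0,1)$, is covered by at most $Cs^{2-d}$ balls of radius $s$.
\item If $0$ has infinite order and $\phi\in C^M(B_1')$ with $M$ quasianalytic, then $B_r'\subset\Sigma(v)$ for some $r>0$.
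\end{enumerate}
\end{theorem}

As far as we know, (ii) is new for non-analytic obstacles even when $F(p)=|p|^2$.

\section{Reduction to a quasilinear problem with a flat right-hand side}\label{s:reduction}

We first recall the classical hodograph transform.

\begin{lemma}[Hodograph transform]\label{l:hodo}
Let $u$ solve \eqref{e:min} and let $z\in\mathcal S_1(u)$. In a half-ball centered at $(z',0)$ there is a solution $v$ of \eqref{e:v}, with $\alpha=1/2$ and
\[
F(p)=\frac{|p|^2}{2(1+p_d)},\qquad\mathcal O=\{p_d>-1\},
\]
such that the map $x'\mapsto(x',\phi(x'))$ locally identifies $\Sigma(v)$ with $\mathcal S_1(u)$. Points of infinite order correspond to each other.
\end{lemma}
\begin{proof}
The Hessian of $F$ is positive definite, since
\[
D^2F(p)\xi\cdot\xi=\frac1{1+p_d}\Big|\xi'-\frac{\xi_d\,p'}{1+p_d}\Big|^2+\frac{\xi_d^2}{(1+p_d)^3}.
\]
The vector $\nabla u(z)$ is the inner unit normal to $\mathcal A$, so $\partial_du(z)>0$. Hence $x\mapsto(x',u(x))$ is a $C^{1,1/2}$ diffeomorphism from a neighborhood of $z$ in $\overline{\Omega_u}$ onto a neighborhood of $(z',0)$ in $\{x_d\ge0\}$, and it is smooth in the interior. Write its inverse as $(x',x_d+v(x))$. At corresponding points, the chain rule gives
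\[
\nabla F(\nabla v)=\Big(-\nabla_{x'}u,\ \frac{1-|\nabla u|^2}2\Big),\qquad\diverg\big(\nabla F(\nabla v)\big)=-\Delta u .
\]
Moreover $v(x',0)=f(x')\ge\phi(x')$, so $\nabla_{x'}v=\nabla\phi$ wherever $v=\phi$. All the claims now follow from \eqref{e:EL}.
\end{proof}

From here on we work in the setting of Theorem \ref{t:local}. Any smooth function on $B_1'$ belongs to $C^M(B'_{1/2})$ for some weight sequence $M$, and we fix such a sequence for $\phi$. Its quasianalyticity is used only in Proposition \ref{p:propagation}.

Let $p_0=\nabla v(0)$. Since $F_{p_d}(p_0)=0$ and $F_{p_dp_d}>0$, near $p_0$ the set $\{F_{p_d}=0\}$ is the graph $\{p_d=\vartheta(p')\}$ of an analytic function.

\begin{proposition}[Approximate extension of the obstacle]\label{p:extension}
There are $r_0,K,C>0$ and $b\in C^2(\overline{B_{r_0}^+})$ such that $b=\phi$ and $\partial_db=\vartheta(\nabla\phi)$ on $B_{r_0}'$, and
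\[
\big|\diverg\big(\nabla F(\nabla b)\big)\big|\le C\,(Km_{k+4}\,x_d)^k\quad\text{in }B_{r_0}^+,\qquad\text{for every integer }k\ge1 .
\]
\end{proposition}
\begin{proof}
We write $t=x_d$.

\emph{Step 1: the formal solution.} Since $F_{p_dp_d}\ne0$, there is a unique formal series $\hat b=\sum_{j\ge0}a_j(x')t^j$ with smooth coefficients such that
\[
a_0=\phi,\qquad a_1=\vartheta(\nabla\phi),\qquad\sum_{i,l}F_{p_ip_l}(\nabla\hat b)\,\partial_{il}\hat b=0 .
\]
We claim that, for small $r_0$,
\begin{equation}\label{e:aj}
\|a_j\|_{C^2(B'_{r_0})}\le C^jM_{j+2}\qquad\text{for }j\ge2 .
\end{equation}
The gradient $\hat p=\nabla\hat b$ is the formal solution of a system
\[
\partial_t\hat p=\sum_{i<d}G_i(\hat p)\,\partial_i\hat p,\qquad\hat p(x',0)=\Pi(\psi(x')),
\]
where $\psi=\nabla\phi$, $\Pi(p')=(p',\vartheta(p'))$, and the matrices $G_i$ are analytic near $p_0$. We use the method of majorants. Each derivative $\partial^\sigma\hat p(z,0)$ of order $|\sigma|=l\ge1$ is a universal polynomial, with nonnegative coefficients, in the derivatives of the $G_i$ at $\Pi(\psi(z))$, the derivatives of $\Pi$ at $\psi(z)$, and the derivatives $\partial^\gamma\psi(z)$ with $|\gamma|\ge1$. In every monomial the orders $|\gamma|$ add up to $l$.

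Put $M_l'=m_2\cdots m_{l+1}$. Then
\[
|\partial^\gamma\psi|\le C^{|\gamma|}|\gamma|!\,M'_{|\gamma|}\quad\text{for }|\gamma|\ge1,\qquad M_i'M_j'\le M'_{i+j}.
\]
So $|\partial^\sigma\hat p(z,0)|$ is at most $M_l'$ times the same polynomial evaluated on analytic majorants which do not depend on $z$. The latter value is the corresponding derivative of the solution of one fixed analytic Cauchy problem. By the Cauchy--Kovalevskaya theorem, $|\partial^\sigma\hat p(z,0)|\le C^l\sigma!\,M_l'$. Since $\partial_t^{j-1}\hat p_d(\cdot,0)=j!\,a_j$, we obtain \eqref{e:aj}.

Set $\lambda_j=Km_{j+4}$. For all large $K$, \eqref{e:aj} gives
\begin{equation}\label{e:aj2}
\|a_{j+2}\|_{C^2}\le C\,8^{-j}\lambda_1\cdots\lambda_j\qquad\text{for }j\ge1,
\end{equation}
where $C$ does not depend on $K$.

\emph{Step 2: summation.} Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and define
\[
b:=a_0+a_1t+a_2t^2+\sum_{j\ge1}c_j,\qquad c_j:=\chi(\lambda_jt)\,a_{j+2}(x')\,t^{j+2}.
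\]
On the support of $c_j$ we have $\lambda_it\le2$ for all $i\le j$. Hence, for $0\le t\le1$, \eqref{e:aj2} yields
\begin{equation}\label{e:cj}
|c_j|+|\nabla c_j|+|D^2c_j|\le Cj^24^{-j}\min\{1,(\lambda_kt)^k\}\qquad\text{whenever }1\le k\le j .
\end{equation}
Thus $b\in C^2$ and $b$ has the required Cauchy data. For small $r_0$ its gradient stays close to $p_0$. The estimate to be proved is then clear where $\lambda_kt\ge1$.

\emph{Step 3: the error.} Let $b_k=\sum_{j\le k+2}a_jt^j$, and allow $t$ to be complex with $|t|\le1/\lambda_k$. By \eqref{e:aj2}, $|D^2b_k|\le C$, and so $|\nabla b_k(x',t)-\Pi(\nabla\phi(x'))|\le C/K$. If $K$ is large and $r_0$ is small, $\nabla b_k$ therefore stays in a small complex ball around $p_0$, near which $F$ is holomorphic. For fixed $x'$, the function
\[
t\mapsto\sum_{i,l}F_{p_ip_l}(\nabla b_k)\,\partial_{il}b_k
\]
is holomorphic on $\{|t|<1/\lambda_k\}$ and bounded independently of $k$. It vanishes to order at least $k+1$ at $t=0$. By the Schwarz lemma it is bounded by $C|\lambda_kt|^k$. Finally, for $0\le t<1/\lambda_k$ we have $b-b_k=\sum_{j>k}c_j$, and \eqref{e:cj} concludes the proof.
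\end{proof}

We now subtract $b$ from $v$ and straighten the conormal direction.

\begin{proposition}[Normal form]\label{p:normal}
There are $r_0\in(0,1)$, a function $w\in C^{1,\alpha}(\overline{B_{r_0}^+})\cap C^2(B_{r_0}^+)$, a Lagrangian $L(x,p)$ and a continuous function $g$ with the following properties.
\begin{enumerate}[(a)]
\item $\diverg(L_p(x,\nabla w))=g$ in $B_{r_0}^+$, and $w\,L_{p_d}(x,\nabla w)=0$ on $B_{r_0}'$.
\item $L$ and $L_p$ are $C^1$ on $\overline{B_{r_0}^+}\times\{|p|\le\eps_0\}$, where $\eps_0>\|\nabla w\|_\infty$, and
\[
|2L-A(x)p\cdot p|\le C|p|^3,\qquad|L_p-A(x)p|\le C|p|^2,\qquad|L_x|\le C|p|^2 .
\]
Here $A$ is a symmetric $C^1$ matrix field, $A(0)=\mathrm{Id}$, and $Ae_d$ is parallel to $e_d$ on $B_{r_0}'$.
\item $|g(x)|\le C(\lambda_kx_d)^k$ for every integer $k\ge1$. The sequence $\lambda_k$ is nondecreasing and unbounded, and $\sum_k1/(k\lambda_k)=\infty$ if $M$ is quasianalytic.
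\item Up to an invertible linear change of $x'$ and a positive constant factor, the restrictions of $w$ and $L_{p_d}(x,\nabla w)$ to $B_{r_0}'$ are $v-\phi$ and $F_{p_d}(\nabla v)$. Near the origin, the same change of variables identifies $\Sigma(v)$ with
\[
\Sigma:=\{z\in B_{r_0}':w(z)=0,\ \nabla w(z)=0\}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Start from $w=v-b$, $g=-\diverg(\nabla F(\nabla b))$, $A=D^2F(\nabla b)$ and
\[
L(x,p)=F(\nabla b+p)-F(\nabla b)-\nabla F(\nabla b)\cdot p=\int_0^1(1-s)\,D^2F(\nabla b+sp)\,p\cdot p\,ds .
\]
On the flat boundary $F_{p_d}(\nabla b)=0$. This and the definition of $\vartheta$ give (a) and (d). The integral formula gives the estimates in (b). For (c) take $\lambda_k=Km_{k+4}$, multiplied by $\log(k+2)$ if $(m_k)$ is bounded.

It remains to normalize $A$. The functions $\tau_i(x')=(A_{id}/A_{dd})(x',0)$, $i<d$, are smooth, because they depend only on $\nabla\phi$. Let $\Psi(x)=(x'+x_d\tau(x'),x_d)$ and $J=\det D\Psi$. Replace $w$, $L$, $g$, $A$ by
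\[
w\circ\Psi,\qquad J\,L\big(\Psi(x),(D\Psi)^{-T}p\big),\qquad J\,g\circ\Psi,\qquad J\,(D\Psi)^{-1}(A\circ\Psi)(D\Psi)^{-T}.
\]
The local diffeomorphism $\Psi$ fixes $\R^{d-1}$ pointwise and preserves $x_d$, so the properties already obtained persist. On $\R^{d-1}$ we have $J=1$, $(D\Psi)^{-T}e_d=e_d$ and $Ae_d=A_{dd}\,D\Psi e_d$. Hence the new matrix maps $e_d$ to $A_{dd}e_d$ there. Finally, we make the block diagonal linear change of variables $x\mapsto A(0)^{1/2}x$, omitting the constant Jacobian. This gives $A(0)=\mathrm{Id}$ and multiplies the $\lambda_k$ by a constant.
\end{proof}

\section{Variational identities}\label{s:variations}

Let $r_1\in(0,r_0/4)$ be a small radius, which we will decrease finitely many times. In Sections \ref{s:variations}--\ref{s:propagation}, all constants depend only on $d$, $\alpha$, the norms $\|w\|_{C^{1,\alpha}}$ and $\|A\|_{C^1}$, and the constant $C$ of Proposition \ref{p:normal}. In particular, \emph{they do not depend on the parameters $z$, $k$, $R$ introduced below}.

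For $z\in B_{r_1}'$ we set
\[
T_z:=A(z)^{1/2},\qquad w_z(x):=w(z+T_zx).
\]
The map $T_z$ preserves the upper half-space. Since $0\in\Sigma$, we may assume that $\|T_z^{\pm1}\|\le\frac{11}{10}$ and that $|w_z|+|\nabla w_z|\le Cr_1^\alpha\le1$ in $B_{r_1}^+$. The function $w_z$ satisfies (a) and (b) of Proposition \ref{p:normal} with
\[
L(z+T_zx,T_z^{-1}p),\qquad T_z^{-1}A(z+T_zx)T_z^{-1},\qquad g(z+T_zx).
\]
In computations with a fixed center $z$, we denote these objects again by $L$, $A$, $g$. The derivatives of $L$ are always evaluated at $(x,\nabla w_z(x))$.

We call a pair of real numbers $(k,R)$ \emph{admissible} if
\[
k\ge2,\qquad0<R\le r_1,\qquad2\lambda_{\lceil k\rceil}R\le1 .
\]
For such a pair let $q(r):=(r/R)^{2k}$. By Proposition \ref{p:normal}(c),
\begin{equation}\label{e:g}
|g|\le C\sqrt{q(r)}\quad\text{in }B_r^+,\qquad\text{for every }r\le R .
\end{equation}
Following \cite{GL,FGS,FSV}, we introduce
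\[
\mu(x):=\frac{A(x)x\cdot x}{|x|^2},\qquad X(x):=\frac{A(x)x}{\mu(x)} .
\]
Then $X\cdot x=|x|^2$, $X\cdot e_d=0$ on the flat boundary, and $|\mu-1|+|DX-\mathrm{Id}|\le C|x|$. We also set
\[
\xi:=X\cdot\nabla w_z,\qquad\zeta:=\frac{x\cdot L_p}{\mu},\qquad\langle f_1,f_2\rangle_r:=r^{1-d}\int_{\hs}\mu f_1f_2 ,
\]
and write $\|\cdot\|_r$ for the associated norm. The truncated height, energy and frequency are
\[
H(r):=\|w_z\|_r^2+q(r),\qquad I(r):=\langle w_z,\zeta\rangle_r+kq(r),\qquad N(r):=\frac{I(r)}{H(r)} .
\]
We write $H_z$ and $N_z$ when the center matters. To measure the errors we use
\begin{gather*}
D(r):=r^{2-d}\int_{B_r^+}|\nabla w_z|^2,\qquad P(r):=r^{3-d}\int_{\hs}|\nabla w_z|^2,\qquad\eps(r):=\sup_{B_r^+}|\nabla w_z|,\\
e(r):=r+\eps(r)+\frac{\eps(r)P(r)}{H(r)+D(r)} .
\end{gather*}
Since $\xi=x\cdot A\nabla w_z/\mu$, we have
\begin{equation}\label{e:xizeta}
\|\xi-\zeta\|_r^2\le C\eps^2P .
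\end{equation}

\begin{lemma}[Frequency identities]\label{l:identities}
Let $z\in B_{r_1}'$ and let $(k,R)$ be admissible. Then $H$ and $I$ are $C^1$ on $(0,R]$, and
\begin{gather}
\sup_{B_r^+}|w_z|^{d+2}\le Cr^{-d}\int_{B_r^+}w_z^2\le C(H+D),\label{e:poincare}\\
H+D\le2(1+N)H,\label{e:coercive}\\
rH'=2\langle w_z,\xi\rangle_r+2kq+O(r)H,\label{e:Hprime}\\
rI'=2\langle\xi,\zeta\rangle_r+2k^2q+O(e)(H+D).\label{e:Iprime}
\end{gather}
In particular $N\ge-\frac12$, and so $|N|\le1+N$.
\end{lemma}
\begin{proof}
We write $w$ for $w_z$. The vector fields below are $C^1$ in $B_r^+$, continuous up to the boundary, and have bounded divergence. So the divergence theorem applies to them.

\emph{Proof of \eqref{e:poincare}.} Let $S=\sup_{B_r^+}|w|\le1$. Then $|w|\ge S/2$ in $B_r^+\cap B_{rS/2}(x_0)$, where $x_0$ is a maximum point. This gives the first inequality. The second follows by integrating $\diverg(w^2x)$ and using Young's inequality. Combining \eqref{e:poincare} with \eqref{e:g} and $q\le H$, we get
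\begin{equation}\label{e:gterms}
r^{2-d}\int_{B_r^+}|g|\big(|w|+|\xi|\big)+r^{3-d}\int_{\hs}|gw|\le Cr^2(H+D).
\end{equation}

\emph{Height derivative.} Since $Ax\cdot e_d=0$ on $B_r'$, we have $\|w\|_r^2=r^{-d}\int_{B_r^+}\diverg(w^2Ax)$. Moreover,
\[
\diverg(w^2Ax)=2\mu w\xi+(d+O(|x|))\mu w^2 .
\]
Differentiating in $r$ and using $rq'=2kq$, we obtain \eqref{e:Hprime}.

\emph{Outer variation.} The field $wL_p$ has no flux through $B_r'$. Therefore
\begin{equation}\label{e:outer}
I=r^{2-d}\int_{B_r^+}\big(L_p\cdot\nabla w+gw\big)+kq .
\end{equation}
By \eqref{e:gterms}, $I\ge D-C(r+\eps)(H+D)$. This proves \eqref{e:coercive} when $r_1$ is small. Differentiating \eqref{e:outer} gives
\begin{equation}\label{e:outer2}
rI'=r^{3-d}\int_{\hs}L_p\cdot\nabla w-(d-2)r^{2-d}\int_{B_r^+}L_p\cdot\nabla w+2k^2q+O(r^2)(H+D).
\end{equation}

\emph{Inner variation.} Let $V=LX-\xi L_p$. On the relatively open subset of $B_r'$ where $L_{p_d}\ne0$, the function $w$ vanishes, and so does its tangential derivative $\xi$. Hence $V\cdot e_d=0$ on $B_r'$. The second derivatives of $w$ cancel in the divergence:
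\[
\diverg V=L\diverg X+L_x\cdot X-\sum_{i,j}L_{p_i}\,\partial_iX_j\,\partial_jw-g\xi .
\]
Since $2L=L_p\cdot\nabla w+O(|\nabla w|^3)$, in $B_r^+$ we find
\[
2\diverg V=(d-2)L_p\cdot\nabla w+O(r+\eps)|\nabla w|^2-2g\xi .
\]
On $\hs$ we have $V\cdot x/r=rL-\mu\xi\zeta/r$. The divergence theorem and \eqref{e:gterms} now give
\[
r^{3-d}\int_{\hs}L_p\cdot\nabla w-2\langle\xi,\zeta\rangle_r=(d-2)r^{2-d}\int_{B_r^+}L_p\cdot\nabla w+O(\eps P)+O(r+\eps)(H+D).
\]
Together with \eqref{e:outer2}, this is \eqref{e:Iprime}.
\end{proof}

\section{Error estimate and frequency monotonicity}\label{s:frequency}

Let $\omega(z,r):=\sup_{z+B_r^+}|w|$. In this section $z\in B_{r_1}'$, the pair $(k,R)$ is admissible, and $\rho\in[0,R]$ satisfies
\begin{equation}\label{e:center}
\text{either}\quad\rho=0\ \text{ and }\ z\in\Sigma,\qquad\text{or}\quad\rho>0\ \text{ and }\ \omega(z,\rho)\le\rho^2 .
\end{equation}

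\begin{lemma}[Error estimate]\label{l:error}
For $\rho/2\le r\le R$, $r>0$, we have
\[
\eps(r)\le Cr^\alpha\qquad\text{and}\qquad\int_{\rho/2}^re(t)\,\frac{dt}t\le Cr^\alpha .
\]
\end{lemma}
\begin{proof}
By \eqref{e:center} and Taylor's formula, $|\nabla w(z)|\le C\rho^\alpha$. This gives the first estimate.

Let $\mathcal E(t)=\int_{B_t^+}|\nabla w_z|^2$ and $t\ge\rho/2$. For a small constant $c$, the radius $\ell=c\,\eps(t)^{1/\alpha}$ is at most $t$, and $|\nabla w_z|\ge\eps(t)/2$ in $B_t^+\cap B_\ell(x_0)$, where $x_0$ is a maximum point. Thus
\[
\eps(t)\le C\mathcal E(t)^{\beta},\qquad\beta=\frac\alpha{d+2\alpha}.
\]
The last term of $e(t)$ vanishes if $\mathcal E(t)=0$. Otherwise it is at most $\eps P/D\le Ct\,\mathcal E^{\beta-1}\mathcal E'$. Its contribution to the integral is therefore at most $C\mathcal E(r)^\beta\le C(r^{d+2\alpha})^\beta=Cr^\alpha$. The other two terms are bounded by $Ct^\alpha$.
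\end{proof}

\begin{theorem}[Uniform frequency monotonicity]\label{t:frequency}
For $\rho/2\le s\le r\le R$, $s>0$, we have
\begin{gather}
\log\frac{1+N(r)}{1+N(s)}\ge\int_s^r\frac{\|\xi-N(t)w_z\|_t^2}{(1+N(t))H(t)}\,\frac{dt}t-Cr^\alpha,\label{e:mono}\\
\Big|\log\frac{H(r)}{H(s)}-2\int_s^rN(t)\,\frac{dt}t\Big|\le Cr^\alpha+C\int_s^rt^\alpha(1+N(t))\,\frac{dt}t .\label{e:doubling}
\end{gather}
\end{theorem}
\begin{proof}
We write $w$ for $w_z$. The identity $I=NH$ implies
\[
\langle\xi,\zeta\rangle+k^2q-N\big(\langle w,\xi\rangle+kq\big)=\langle\xi-Nw,\zeta-Nw\rangle+(k-N)^2q .
\]
We also have $2\langle\xi-Nw,\zeta-Nw\rangle\ge\|\xi-Nw\|^2-\|\xi-\zeta\|^2$. Hence Lemma \ref{l:identities} and \eqref{e:xizeta} give
\[
rN'=\frac{rI'-NrH'}H\ge\frac{\|\xi-Nw\|^2}H-Ce\,(1+N).
\]
Next, by \eqref{e:Hprime}, \eqref{e:xizeta} and \eqref{e:coercive},
\[
\Big|\frac{rH'}H-2N\Big|\le Cr+C\eps\sqrt{\frac PH}\le Cr+C\eps\Big(\frac P{H+D}+\frac{H+D}H\Big)\le Ce+C\eps(1+N).
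\]
We divide the first inequality by $1+N$, integrate both, and apply Lemma \ref{l:error}.
\end{proof}

We now fix $r_1$ so small that $Cr_1^\alpha\le\log2$ for the constant $C$ of Theorem \ref{t:frequency}.

\section{Propagation of smallness and unique continuation}\label{s:propagation}

In the next lemma the ratio $r/\rho$ may be arbitrarily large. This is what allows us to treat weight sequences with no growth condition.

\begin{lemma}[Three-ball inequality]\label{l:three}
There are constants $\theta\in(0,1)$ and $k_0\ge2$ with the following property. Let $z\in B_{r_1}'$, $k\ge k_0$ and $0<\rho\le r$, and let $(k,8r)$ be admissible. Then
\[
\omega(z,\rho)\le\min\Big\{\rho^2,\Big(\frac\rho{2r}\Big)^k\Big\}\qquad\Longrightarrow\qquad\omega(z,2r)\le2^{-\theta k}.
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{t:frequency} with $R=8r$, and let $\Lambda=1+N(4r)$. By \eqref{e:mono}, we have $1+N\le2\Lambda$ on $[\rho/2,4r]$ and $1+N\ge\Lambda/2$ on $[4r,8r]$. By \eqref{e:doubling},
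\[
\log\frac{H(4r)}{H(\rho/2)}\le6\Lambda\log\frac{8r}\rho+C,\qquad\log\frac{H(8r)}{H(4r)}\ge\frac\Lambda2\log2-C .
\]
Now $H(\rho/2)\le C(\rho/2r)^{2k}$, $H(8r)\le C$ and $8r/\rho\le(2r/\rho)^3$. Therefore
\[
H(4r)\le C\Big(\frac\rho{2r}\Big)^{2k-18\Lambda}\qquad\text{and}\qquad H(4r)\le C2^{-\Lambda/2}.
\]
We use the first bound if $\Lambda\le k/18$, and the second otherwise. In both cases $\Lambda H(4r)\le C2^{-k/72}$. Since $B_{2r}^+\subset T_zB_{4r}^+$, the inequalities \eqref{e:poincare} and \eqref{e:coercive} give $\omega(z,2r)^{d+2}\le C2^{-k/72}$. We take $\theta=\frac1{144(d+2)}$ and $k_0$ large.
\end{proof}

We say that $w$ is \emph{flat} if $\omega(0,r)=O(r^k)$ as $r\to0$, for every $k$.

\begin{proposition}[Unique continuation along the boundary]\label{p:propagation}
If $M$ is quasianalytic and $w$ is flat, then $B_{r_1}'\subset\Sigma$.
\end{proposition}
\begin{proof}
For large $j\in\N$ define
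\begin{align*}
K_j&:=\max\{k\in\N:16\lambda_k\le2^j\},\\
Z_j&:=\{z\in B_{r_1}':\omega(z,\rho)\le\rho^{K_j}\ \text{ for some }\rho\in(0,2^{-j}]\}.
\end{align*}
The sequence $K_j$ is nondecreasing and tends to infinity. We only consider $j$ so large that $K_{j-1}\ge k_0$ and $8\cdot2^{-j}\le r_1$. Then $(k,8\cdot2^{-j})$ is admissible for all $k\in[2,K_j]$. Moreover $Z_j\subset Z_{j-1}$, and $0\in Z_j$ because $w$ is flat.

Let $l_j$ be the largest integer $l\ge0$ with $\theta^lK_j\ge jK_{j-1}$, and let $l_j=0$ if there is none. We claim that
\begin{equation}\label{e:chain}
z\in Z_j,\quad y\in B_{r_1}',\quad|y-z|\le l_j2^{-j}\qquad\Longrightarrow\qquad y\in Z_{j-1}.
\end{equation}
We may assume $l_j\ge1$. Put $r=2^{-j}$, and choose points $z=z_0,z_1,\dots,z_{l_j}=y$ on the segment $[z,y]$ with $|z_{i+1}-z_i|\le r$. We show by induction that
\begin{equation}\label{e:chain2}
\omega(z_i,r)\le2^{-\theta^iK_j}\qquad\text{for }1\le i\le l_j .
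\end{equation}
Note that $\omega(z_{i+1},r)\le\omega(z_i,2r)$. The case $i=1$ follows from Lemma \ref{l:three} at $z_0$, with $k=K_j$ and with the radius $\rho$ from the definition of $Z_j$. Suppose that \eqref{e:chain2} holds for some $i<l_j$. Then $k=\theta^iK_j$ satisfies $k\ge jK_{j-1}\ge\max\{k_0,2j\}$, so $2^{-k}\le r^2$. Lemma \ref{l:three} at $z_i$, with this $k$ and with $\rho=r$, gives \eqref{e:chain2} for $i+1$. At the last step we obtain $\omega(y,r)\le2^{-jK_{j-1}}=r^{K_{j-1}}$, which proves \eqref{e:chain}.

Next we compute the total distance covered. If $k>K_{j-1}$, then $\lambda_k>2^j/32$. Hence
\[
\sum_{K_{j-1}<k\le K_j}\frac1{k\lambda_k}\le\frac{32}{2^j}\log\frac{K_j}{K_{j-1}}\le\frac{32}{2^j}\Big((l_j+1)\log\frac1\theta+\log j\Big).
\]
Summing in $j$ and using Proposition \ref{p:normal}(c), we find that $\sum_jl_j2^{-j}=+\infty$.

Now fix $y\in B_{r_1}'$ and a large $j$. Choose $j'>j$ with $\sum_{j<i\le j'}l_i2^{-i}\ge|y|$. Starting from $0\in Z_{j'}$ and applying \eqref{e:chain} repeatedly along the segment $[0,y]$, we get $y\in Z_j$. As $j$ is arbitrary, $\omega(y,\rho)\le\rho^2$ along a sequence $\rho\to0$. So $y\in\Sigma$.
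\end{proof}

\section{Blow-up near a point of finite order}\label{s:blowup}

In this section and in Subsections \ref{ss:packing} and \ref{ss:covering} we assume that $w$ is \emph{not} flat. Constants may now depend on $w$. We put $n:=d-2$, and all planes are affine subspaces of $\R^{d-1}$.

\subsection{Frequency bounds and compactness}

There is $k_1\ge1$ such that $\omega(0,r)\ge r^{k_1}$ along a sequence $r\to0$. We fix $k=(d+2)k_1\ge4$ and a radius $R$ such that $(k,R)$ is admissible.

Let $z\in\Sigma\cap B_{r_1}'$. By Theorem \ref{t:frequency} with $\rho=0$, the function $N_z$ is bounded, it has a limit $N_z(0^+)$, and $H_z(r)=r^{2N_z(0^+)+o(1)}$. Since $H_z(r)\le Cr^{2+2\alpha}$, we have $N_z(0^+)\ge1+\alpha$. At the origin, \eqref{e:poincare} and \eqref{e:coercive} give $N_0(0^+)\le k/2\le k-2$. For fixed $r$, the function $N_z(r)$ is continuous in $z$. So, by \eqref{e:mono}, there is $r_2>0$ such that
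\[
N_z(r)\le k-1\qquad\text{for all }\ z\in\Sigma_*:=\Sigma\cap\overline{B_{r_2}'}\ \text{ and }\ r\le10r_2 .
\]
For $z\in\Sigma_*$ we define a monotone version of the frequency and, for $r\le r_2$, its pinching:
\[
\Nb(z,r):=\sup_{0<s\le r}N_z(s)\in[1+\alpha,k-1],\qquad W(z,r):=\Nb(z,10r)-\Nb(z,r)+r^\alpha .
\]
For $0<s\le r\le10r_2$, Theorem \ref{t:frequency} gives $|\Nb(z,r)-N_z(r)|\le Cr^\alpha$ and
\begin{gather}
\Big|\log\frac{H_z(r)}{H_z(s)}-2\int_s^r\Nb(z,t)\,\frac{dt}t\Big|\le Cr^\alpha,\label{e:F1}\\
\int_s^r\frac{\|\xi-N_z(t)w_z\|_t^2}{H_z(t)}\,\frac{dt}t\le C\big(\Nb(z,r)-\Nb(z,s)+r^\alpha\big).\label{e:F2}
\end{gather}
By \eqref{e:F1} we have $H_z(r)\ge cr^{2k-2}$. Using also \eqref{e:poincare} and \eqref{e:coercive}, we get
\begin{equation}\label{e:F3}
q(r)\le Cr^2H_z(r),\qquad r^{-d}\int_{B_r^+}\big(w_z^2+r^2|\nabla w_z|^2\big)\le CH_z(r).
\end{equation}
Finally, the monotonicity of $\Nb$ implies
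\begin{equation}\label{e:Wsum}
\int_s^rW(z,t)\,\frac{dt}t\le C\big(\Nb(z,10r)-\Nb(z,s)+r^\alpha\big)\qquad\text{for }0<s\le r\le r_2 .
\end{equation}
For a given center $z$ and scale $r$, we use the rescalings
\[
w_{z,r}(x):=\frac{w_z(rx)}{\sqrt{H_z(r)}},\qquad\hat y:=\frac{T_z^{-1}(y-z)}r .
\]

\begin{lemma}[Compactness]\label{l:compact}
Let $z_j\in\Sigma_*$ and $\rho_j\to0$. A subsequence of $w_j:=w_{z_j,\rho_j}$ converges, weakly in $H^1(B_t^+)$ for every $t$, to a harmonic function $w_\infty\not\equiv0$ on $\R^d_+$. If $y_j\in\Sigma_*$ and $\hat y_j\to y$, then for every $t>0$
\begin{equation}\label{e:h}
\frac{H_{y_j}(t\rho_j)}{H_{z_j}(\rho_j)}\longrightarrow h_y(t):=t^{1-d}\int_{(\partial B_t(y))^+}w_\infty^2>0 .
\end{equation}
Moreover, for $0<t_1<t_2$,
\begin{equation}\label{e:hN}
2\int_{t_1}^{t_2}\Nb(y_j,t\rho_j)\,\frac{dt}t\longrightarrow\log\frac{h_y(t_2)}{h_y(t_1)} .
\end{equation}
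\end{lemma}
\begin{proof}
The $H^1$ bounds follow from \eqref{e:F1} and \eqref{e:F3}. The rescaled fluxes
\[
V_j(x):=\rho_jH_{z_j}(\rho_j)^{-1/2}L_p\big(\rho_jx,\nabla w_{z_j}(\rho_jx)\big)
\]
satisfy $|V_j-\nabla w_j|\le o(1)|\nabla w_j|$ and, by \eqref{e:g}, $\diverg V_j\to0$, uniformly on bounded sets. So $w_\infty$ is harmonic.

The functions
\[
H_{z_j}(\rho_j)^{-1/2}w_{y_j}(\rho_jx)=w_j\big(\hat y_j+T_{z_j}^{-1}T_{y_j}x\big)
\]
converge to $w_\infty(y+x)$ weakly in $H^1(B_t^+)$, since $T_{z_j}^{-1}T_{y_j}\to\mathrm{Id}$. The trace operator is compact, and $q$ is negligible by \eqref{e:F3}. This proves the convergence in \eqref{e:h}. In particular $h_0(1)=1$, so $w_\infty\not\equiv0$. If $h_y$ vanished at one radius, it would vanish at all radii by \eqref{e:F1}, which is impossible. Now \eqref{e:hN} follows from \eqref{e:F1}.
\end{proof}

Arguing by contradiction with \eqref{e:h}, and decreasing $r_2$, we obtain
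\begin{equation}\label{e:compare}
H_y(r)\le CH_z(r)\qquad\text{for }y,z\in\Sigma_*,\quad|y-z|\le2r,\quad r\le r_2 .
\end{equation}

\subsection{Homogeneity and the spine}

Let $U:=B_1(4e_d)$.

\begin{lemma}[Almost homogeneity]\label{l:homog}
For $y,z,r$ as in \eqref{e:compare},
\[
\big\|(x-\hat y)\cdot\nabla w_{z,r}-\Nb(y,r)\,w_{z,r}\big\|_{L^2(U)}^2\le CW(y,r).
\]
\end{lemma}
\begin{proof}
We use \eqref{e:F2} at the center $y$ on the interval $[r,10r]$. There $|N_y(t)-\Nb(y,r)|\le CW(y,r)\le C$ and $|X-x|\le Cr^2$. With \eqref{e:F1} and \eqref{e:F3}, this gives
\[
r^{-d}\int_{B_{10r}^+\setminus B_r}\big|\tilde x\cdot\nabla w_y(\tilde x)-\Nb(y,r)w_y(\tilde x)\big|^2\,d\tilde x\le CH_y(r)W(y,r).
\]
Substitute $x=\hat y+T_z^{-1}T_y\tilde x/r$. The operator $\tilde x\cdot\nabla_{\tilde x}$ becomes $(x-\hat y)\cdot\nabla_x$. The image of the half-annulus contains $U$, because $3\le|x-\hat y|\le8$ on $U$ and $\|T_y^{\pm1}\|,\|T_z^{\pm1}\|\le\frac{11}{10}$. We conclude by \eqref{e:compare}.
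\end{proof}

In the setting of Lemma \ref{l:compact}, suppose that $|y_j-z_j|\le2\rho_j$, $W(y_j,\rho_j)\to0$ and $\Nb(y_j,\rho_j)\to\kappa$. Then $\kappa\ge1+\alpha$, and Lemma \ref{l:homog} gives
\begin{equation}\label{e:euler}
(x-y)\cdot\nabla w_\infty=\kappa\,w_\infty
\end{equation}
in $U$. By analyticity this holds in all of $\R^d_+$, so $w_\infty$ is $\kappa$-homogeneous about $y$.

\begin{lemma}[Limits with a maximal spine]\label{l:spine}
In the setting of Lemma \ref{l:compact}, assume that \eqref{e:euler} holds, with the same $\kappa>1$, for all points $y$ of an $n$-plane $V$. If $y_j\in\Sigma_*$ and $\hat y_j\to y_*$, then $y_*\in V$ and $\Nb(y_j,t\rho_j)\to\kappa$ for every $t>0$.
\end{lemma}
\begin{proof}
Subtracting the identities \eqref{e:euler}, we see that $w_\infty$ is invariant along $V$. In polar coordinates $(\varrho,\varphi)$ around $V$, it is therefore equal to
\[
\varrho^\kappa(c_1\cos\kappa\varphi+c_2\sin\kappa\varphi),\qquad(c_1,c_2)\ne0 .
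\]
Away from $V$, this function is smooth up to the boundary and its gradient does not vanish. If $y_*\notin V$, we would have $h_{y_*}(t)\ge ct^2$ for small $t$. But \eqref{e:hN} and $\Nb\ge1+\alpha$ give $h_{y_*}(t)\le h_{y_*}(1)t^{2+2\alpha}$ for $t\le1$. Hence $y_*\in V$ and $h_{y_*}(t)=t^{2\kappa}h_{y_*}(1)$. The last claim follows from \eqref{e:hN} on $[t/2,t]$ and on $[t,2t]$, since $\Nb$ is monotone.
\end{proof}

We draw two quantitative consequences.

\begin{lemma}[Approximation by planes]\label{l:planes}
For every $x_0\in\R^{d-1}$ and $r\le r_2$ there is an $n$-plane $V$ such that
\[
\dist(y,V)^2\le Cr^2W(y,r)\qquad\text{for all }y\in\Sigma_*\cap B_r(x_0).
\]
\end{lemma}
\begin{proof}
For $z\in\Sigma_*$, let $\pi$ be the projection of $L^2(U)$ onto the orthogonal complement of $w_{z,r}$. Consider the linear map
\[
\mathcal T:\R^{d-1}\to L^2(U),\qquad\mathcal Ta=\pi(a\cdot\nabla w_{z,r}).
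\]
We claim that there is $\delta_0>0$ such that $W(z,r)\le\delta_0$ implies $\|\mathcal T\|\ge\delta_0$.

Otherwise we find a sequence as in Lemma \ref{l:compact}, and numbers $c_{ij}$, such that $W(z_j,\rho_j)\to0$ and $\|\partial_iw_j-c_{ij}w_j\|_{L^2(U)}\to0$ for all $i<d$. The $c_{ij}$ are bounded, because $\|w_j\|_{L^2(U)}\to\|w_\infty\|_{L^2(U)}>0$. In the limit, $\partial_iw_\infty=c_iw_\infty$ in $U$, hence in $\R^d_+$. By \eqref{e:euler} with $y=0$, the two sides are homogeneous of different degrees, so both vanish. Then $w_\infty$ is a nonzero affine function of $x_d$ which is homogeneous of degree $\kappa>1$. This is absurd, and the claim follows.

If $W(y,r)>\delta_0$ for all $y\in\Sigma_*\cap B_r(x_0)$, any $n$-plane through $x_0$ will do. Otherwise choose $z\in\Sigma_*\cap B_r(x_0)$ with $W(z,r)\le\delta_0$, and a unit vector $\psi\in L^2(U)$ with $|\mathcal T^*\psi|\ge\delta_0$. Apply $\pi$ to the function in Lemma \ref{l:homog}, and take the scalar product with $\psi$. For every $y\in\Sigma_*\cap B_r(x_0)$ we get
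\[
\big|\hat y\cdot\mathcal T^*\psi-c_0\big|^2\le CW(y,r),\qquad c_0:=\big(\pi(x\cdot\nabla w_{z,r}),\psi\big)_{L^2(U)} .
\]
The plane $V=\{y:\hat y\cdot\mathcal T^*\psi=c_0\}$ has the required property.
\end{proof}

\begin{lemma}[Spreading of the frequency]\label{l:spread}
Let $n\ge1$. For all $\eta,\tau\in(0,1)$ there is $\delta\in(0,r_2)$ with the following property. Let $z\in\Sigma_*$, $r\le\delta$ and $\kappa\in\R$, and suppose that
\[
\{y\in\Sigma_*\cap B_r(z):\ \kappa-\delta\le\Nb(y,r)\le\Nb(y,10r)\le\kappa\}
\]
is not contained in the $\tau r$-neighborhood of any $(n-1)$-plane. Then $\Nb(z,\eta r)\ge\kappa-\eta$.
\end{lemma}
\begin{proof}
Suppose that this fails for $z_j,\rho_j,\kappa_j$, with $\delta_j\to0$. We may assume that $\kappa_j\to\kappa$ and that Lemma \ref{l:compact} applies. In the given set choose points $y_j^0,\dots,y_j^n$, each at distance at least $\tau\rho_j$ from the affine span of the previous ones. Along a subsequence, the points $\hat y_j^i$ converge to $n+1$ affinely independent points. At each of them \eqref{e:euler} holds with the same $\kappa$, so it holds on their affine span. Lemma \ref{l:spine} with $y_j=z_j$ gives $\Nb(z_j,\eta\rho_j)\to\kappa$, a contradiction.
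\end{proof}

\section{Measure estimates and proof of Theorem \ref{t:main}}

In the first two subsections $n=d-2\ge1$, and all balls are balls of $\R^{d-1}$. For a finite measure $\nu$ on $\R^{d-1}$ we set
\[
\beta_\nu(y,s)^2:=\inf_V\ s^{-n-2}\int_{B_s(y)}\dist(x,V)^2\,d\nu(x),
\]
where $V$ ranges over the $n$-planes. We use two published results.

\begin{theorem}[Discrete Reifenberg theorem; {\cite[Theorem 3.4]{NV}, \cite[Theorem 1.1]{Mis}}]\label{t:reif}
There is $C_R=C_R(d)$ with the following property. Let $B_{s_i}(y_i)\subset B_{2t}(x)$ be disjoint balls and let $\nu=\sum_is_i^n\delta_{y_i}$. If
\[
\int_{B_\rho(x_1)}\int_0^\rho\beta_\nu(y,s)^2\,\frac{ds}s\,d\nu(y)\le\rho^n\qquad\text{for every }B_\rho(x_1)\subset B_{2t}(x),
\]
then $\nu(B_t(x))\le C_Rt^n$.
\end{theorem}

\begin{theorem}[Azzam--Tolsa \cite{AT}]\label{t:AT}
Let $E$ be a Borel set with $\HH^n(E)<\infty$, and let $\nu$ be the restriction of $\HH^n$ to $E$. If $\int_0^1\beta_\nu(y,s)^2\,\frac{ds}s<\infty$ for $\nu$-almost every $y$, then $E$ is rectifiable.
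\end{theorem}

If $\nu$ is supported in $\Sigma_*$, Lemma \ref{l:planes} gives
\begin{equation}\label{e:beta}
\beta_\nu(y,s)^2\le Cs^{-n}\int_{B_s(y)}W(x,s)\,d\nu(x)\qquad\text{for }s\le r_2 .
\end{equation}

\subsection{Packing}\label{ss:packing}

\begin{lemma}[Packing estimate]\label{l:packing}
There are $\eta\in(0,\min\{r_2,\frac1{10}\})$ and $C_P\ge1$ with the following property. Let $r\le\eta$, and let $B_{s_i}(y_i)$ be finitely many disjoint balls with $y_i\in\Sigma_*\cap B_r(x_0)$, $s_i\le r$ and
\[
\Nb(y_i,10r)-\Nb(y_i,s_i)\le\eta .
\]
Then $\sum_is_i^n\le C_Pr^n$.
\end{lemma}
\begin{proof}
Let $\sigma_t=\sum_{s_i\le t}s_i^n\delta_{y_i}$. We prove by induction on the scale that, for $t\le r/2$,
\begin{equation}\label{e:induct}
\sigma_t(B_t(x))\le C_Rt^n\qquad\text{for all }x .
\end{equation}
This is trivial for $t<\min_is_i$. Fix $t\le r/2$ and assume \eqref{e:induct} at all scales up to $t/2$. Then
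\begin{equation}\label{e:coarse}
\sigma_s(B_s(x))\le C(d)\,s^n\qquad\text{for all }x\text{ and all }s\le4t .
\end{equation}
Indeed, we bound $\sigma_{s/8}(B_s(x))$ by covering $B_s(x)$ with balls of radius $s/8$. By disjointness, at most $C(d)$ centers in $B_s(x)$ have $s/8<s_i\le s$.

Let $\nu$ be the restriction of $\sigma_t$ to $B_t(x)$, and let $\rho\le2t$. We have $\beta_\nu(y_i,s)=0$ unless $B_s(y_i)$ contains a second center. In that case, by disjointness, $s_l<s$ for every center $y_l\in B_s(y_i)$, including $y_i$. Hence \eqref{e:beta}, Fubini's theorem, \eqref{e:coarse} and \eqref{e:Wsum} give
\begin{align*}
\int_{B_\rho(x_1)}\int_0^\rho\beta_\nu(y,s)^2\,\frac{ds}s\,d\nu(y)
&\le C\sum_{\substack{y_l\in B_{2\rho}(x_1)\\ s_l<\rho}}s_l^n\int_{s_l}^\rho\frac{\sigma_s(B_s(y_l))}{s^n}\,W(y_l,s)\,\frac{ds}s\\
&\le C(\eta+\eta^\alpha)\rho^n .
\end{align*}
For small $\eta$, Theorem \ref{t:reif} gives \eqref{e:induct} at scale $t$. The lemma now follows from \eqref{e:coarse} with $t=r/2$ and $s=r$.
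\end{proof}

\subsection{Covering and rectifiability}\label{ss:covering}

\begin{proposition}[Covering estimate]\label{p:cover}
There is $C$ such that, for all $x$ and all $0<s\le r$, the set $\Sigma_*\cap B_r(x)$ is covered by at most $C(r/s)^n$ balls of radius $s$. Moreover, $\Sigma_*$ is rectifiable.
\end{proposition}
\begin{proof}
Take $\eta$ and $C_P$ from Lemma \ref{l:packing}. Let $\tau\le\frac1{10}$ be a constant, to be chosen in terms of $d$ and $C_P$. Take $\delta=\delta(\eta,\tau)\le\eta$ from Lemma \ref{l:spread}.

Fix $s\le\delta$, and let $\mathcal P(E)$ be the least number of balls of radius $s$ that cover a set $E$. Let $\Theta(\kappa)$ be the supremum of $(s/r)^n\mathcal P(E)$ over all pairs $(E,r)$ with
\[
s\le r\le\delta,\qquad E\subset\Sigma_*,\qquad\operatorname{diam}E<r,\qquad\Nb(\cdot,10r)\le\kappa\ \text{ on }E .
\]
Since $s$ is fixed, $\Theta(\kappa)$ is finite. Also $\Theta(\kappa)=0$ for $\kappa\le1$. As $\Sigma_*$ is bounded, it suffices to bound $\Theta(k)$ independently of $s$.

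Let $(E,r)$ be as above. For $y\in E$ and $t\le r$ put
\[
Y(y,t):=\{x\in E\cap B_t(y):\Nb(x,10\tau t)\ge\kappa-\delta\}.
\]
We call $(y,t)$ \emph{thin} if $Y(y,t)$ lies in the $\tau t$-neighborhood of an $(n-1)$-plane. Let $t(y)$ be the largest $t\in\{r,r/2,r/4,\dots\}$ such that $(y,t)$ is thin or $\tau t<s$. Then $t(y)\ge s$.

We claim that there are finitely many points $y_i\in E$ such that, with $t_i=t(y_i)$,
\begin{equation}\label{e:first}
E\subset\bigcup_iB_{t_i}(y_i)\qquad\text{and}\qquad\sum_it_i^n\le C\,r^n,\quad C=5^nC_P .
\end{equation}
If $t(y)=r$ for some $y$, one ball is enough. Otherwise, no pair $(y,2t(y))$ is thin, and Lemma \ref{l:spread} gives $\Nb(y,t(y)/5)\ge\kappa-\eta$ for all $y\in E$. Vitali's lemma provides disjoint balls $B_{t_i/5}(y_i)$ such that the balls $B_{t_i}(y_i)$ cover $E$. Lemma \ref{l:packing} then yields \eqref{e:first}.

If $\tau t_i<s$, then $\mathcal P(B_{t_i}(y_i))\le C(d)\tau^{-n-1}\le C(d)\tau^{-n-1}(t_i/s)^n$. If $\tau t_i\ge s$, then $(y_i,t_i)$ is thin. In this case we split $Y(y_i,t_i)$ into at most $C(d)\tau^{1-n}$ sets of diameter less than $\tau t_i$, each of which has $\mathcal P\le\Theta(\kappa)(\tau t_i/s)^n$. We split the rest of $E\cap B_{t_i}(y_i)$ into at most $C(d)\tau^{-n-1}$ such sets, each of which has $\mathcal P\le\Theta(\kappa-\delta)(\tau t_i/s)^n$. Summing over $i$, we obtain
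\[
\Theta(\kappa)\le C(d)\,C_P\big(\tau^{-n-1}+\tau\,\Theta(\kappa)+\tau^{-1}\Theta(\kappa-\delta)\big).
\]
Choose $\tau$ so that $C(d)C_P\tau\le\frac12$. Then $\Theta(\kappa)\le C(1+\Theta(\kappa-\delta))$. After $\lceil k/\delta\rceil$ iterations we get $\Theta(k)\le C$, as required.

Now let $\nu$ be the restriction of $\HH^n$ to $\Sigma_*$. We have shown that $\nu(B_r(x))\le Cr^n$ for all balls. By \eqref{e:beta}, Fubini's theorem and \eqref{e:Wsum},
\[
\int\int_0^{r_2}\beta_\nu(y,s)^2\,\frac{ds}s\,d\nu(y)\le C\int\int_0^{r_2}W(x,s)\,\frac{ds}s\,d\nu(x)<\infty .
\]
Theorem \ref{t:AT} gives the rectifiability.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:local}]
We first show that $0$ has infinite order if and only if $w$ is flat. If $w$ is flat, then $\nabla w$ also vanishes to infinite order at the origin, because
\[
\sup_{B_r^+}|\nabla w|\le C\Big(\frac{\omega(0,2r)}\ell+\ell^\alpha\Big)\qquad\text{for every }\ell\in(0,r].
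\]
So $0$ has infinite order, by Proposition \ref{p:normal}(d).

Conversely, suppose that $0$ has infinite order and that $w$ is not flat. Apply Lemma \ref{l:compact} with $z_j=0$. Since $H_0(r)\ge cr^{2k-2}$, both $w_j$ and $V_j\cdot e_d$ tend to zero locally uniformly on $\R^{d-1}$. Hence $w_\infty$ has zero trace, and $\int_{\R^d_+}\nabla w_\infty\cdot\nabla\varphi=0$ for every $\varphi\in C_c^\infty(\R^d)$. The extension of $w_\infty$ by zero is then harmonic in $\R^d$. This forces $w_\infty\equiv0$, a contradiction.

Part (ii) now follows from Proposition \ref{p:propagation}, and part (i) for $d\ge3$ follows from Proposition \ref{p:cover}.

Finally let $d=2$ and let $w$ be not flat. Suppose that there are points $y_j\in\Sigma\setminus\{0\}$ with $y_j\to0$. We blow up with $z_j=0$ and $\rho_j=|y_j|$. Since $W(0,\rho_j)\to0$, the identity \eqref{e:euler} holds on the $0$-plane $V=\{0\}$. Lemma \ref{l:spine} then contradicts $|\hat y_j|=1$. So the origin is isolated in $\Sigma$, which proves (i).
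\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:hodo}, after a translation and a dilation, Theorem \ref{t:local} applies at each point of $\mathcal S_1(u)$. Let $\Gamma_\infty$ be the set of points of $\mathcal S_1(u)\cap\Gamma$ of infinite order. By part (ii), $\Gamma_\infty$ is the interior of $\mathcal S_1(u)\cap\Gamma$ in $\Gamma$. By part (i), a point of finite order has a neighborhood which does not meet this interior. Since $\mathcal S_1(u)\cap\Gamma$ is closed in $\Gamma$, the set $\Gamma_\infty$ is both open and closed in $\Gamma$.

If $\Gamma_\infty=\Gamma$, then $u$ is harmonic on one side of the smooth hypersurface $\Gamma$, with $u=0$ and $|\nabla u|=1$ on $\Gamma$. Such a hypersurface is analytic by the theorem of Kinderlehrer and Nirenberg \cite{KN}. This is case (a), and here $\Gamma$ contains no branching points. If $\Gamma_\infty=\emptyset$, we cover $\mathcal S_1(u)\cap K$ with finitely many of the neighborhoods given by part (i), and obtain (b).
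\end{proof}

\appendix

\section{Smooth containers: proofs of Theorem \ref{t:sharp} and Corollary \ref{c:generic}}

The first proof carries out, inside the class $C^M$, the $C^\infty$ example from the introduction of \cite{FSV}.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
The sequence $\eps_k=1/(km_k)$ is decreasing and summable, so $k\eps_k\to0$. Choose integers $n_j$ with $n_j\eps_{n_j}+\sum_{k>n_j}\eps_k\le2^{-j}$, and set
\[
a_k:=\sum_{j\ge1}\eps_{\max\{k,n_j\}}\quad(k\ge1),\qquad a_0:=a_1 .
\]
Then $(a_k)$ is nonincreasing and summable, and $a_k/\eps_k\to\infty$. By \cite[Theorem 1.3.5]{Hor}, there is a nonnegative $\psi\in C_c^\infty(\R)$ with $\int\psi=1$ and $|\psi^{(k)}|\le2^k/(a_0\cdots a_k)$. Hence $|\psi^{(k)}|\le C_hh^kk!\,M_k$ for every $h>0$. Since $M_iM_j\le M_{i+j}$, every translate of a dilate of $\psi(x_1)\cdots\psi(x_{d-1})$ has finite norm
\[
\|\varphi\|_M:=\sup_\gamma\frac{\|\partial^\gamma\varphi\|_\infty}{|\gamma|!\,M_{|\gamma|}} .
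\]
Choose countably many such functions $\varphi_i$ with $\bigcup_i\{\varphi_i>0\}=\R^{d-1}\setminus K$, and let
\[
\phi:=-\sum_i2^{-i}\varphi_i/\|\varphi_i\|_M .
\]
Then $\phi\in C^M(\R^{d-1})$, $\phi\le0$ and $\{\phi=0\}=K$.

The function $u=\max\{x_d,0\}$ satisfies $\Omega_u\subset\mathcal A$. Every competitor in \eqref{e:min} satisfies $|\nabla\tilde u|^2+\mathbf 1_{\{\tilde u>0\}}\ge2\partial_d\tilde u$ almost everywhere, with equality for $u$. The integral of the right-hand side depends only on the boundary values, so $u$ solves \eqref{e:min}. Clearly $\mathcal S_1(u)=\mathcal C_1(u)=K\cap B_1'$, and the relative boundary of this set is $\partial K\cap B_1'$.
\end{proof}

The second proof is a category version of the idea behind Mandelbrojt's decomposition of a smooth function into two quasianalytic ones; see \cite{RSW}.

\begin{proof}[Proof of Corollary \ref{c:generic}]
Let $\|\phi\|_l=\max_{|\gamma|\le l}\|\partial^\gamma\phi\|_{L^\infty(B_1')}$. For $j\ge1$, let $\mathcal U_j$ be the set of $\phi\in C^\infty(\overline{B_1'})$ such that
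\begin{equation}\label{e:Uj}
\max\{j,\|\phi\|_l\}<\sum_{j<k\le l}\frac1k\qquad\text{for some }l>j .
\end{equation}
This set is open. It is dense, because it contains all polynomials.

Let $\phi\in\bigcap_j\mathcal U_j$. Put $j_0=1$, and let $j_{i+1}$ be an index $l$ satisfying \eqref{e:Uj} for $j=j_i$. Let $\Lambda_i$ be the corresponding sum, so that $j_i<\Lambda_i\le j_{i+1}$. Define $m_1=1$ and $m_k=\Lambda_i$ for $j_i<k\le j_{i+1}$. This sequence is nondecreasing, and each block contributes $1$ to the series \eqref{e:qa}. Moreover $\|\phi\|_k\le m_k\le M_k$ for $k\ge2$. So Theorem \ref{t:main} applies to $\phi$.

It remains to exclude alternative (a). For a ball $B\subset B_1'$ with rational center and radius, and for $C\in\N$, consider the functions with $|\partial^\gamma\phi|\le C^{|\gamma|+1}|\gamma|!$ in $B$ for all $\gamma$. They form a closed set. This set has empty interior, as one sees by adding a small bump function supported in $B$. Hence the nowhere analytic functions form a residual set, and for them (a) cannot occur.
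\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AC} H.~W. Alt, L.~A. Caffarelli. Existence and regularity for a minimum problem with free boundary. \emph{J. Reine Angew. Math.} 325 (1981).

\bibitem{AFS} G. Andreucci, M. Focardi, E. Spadaro. On the free boundary for thin obstacle problems with Sobolev variable coefficients. arXiv:2407.16211.

\bibitem{AT} J. Azzam, X. Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{Bang} T. Bang. The theory of metric spaces applied to infinitely differentiable functions. \emph{Math. Scand.} 1 (1953).

\bibitem{CSS} L.~A. Caffarelli, S. Salsa, L. Silvestre. Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian. \emph{Invent. Math.} 171 (2008).

\bibitem{CLS} H. Chang-Lara, O. Savin. Boundary regularity for the free boundary in the one-phase problem. \emph{Contemp. Math.} 723 (2019); arXiv:1709.03371.

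\bibitem{DV} A. Debrouwere, J. Vindas. Quasianalytic functionals and ultradistributions as boundary values of harmonic functions. arXiv:2011.06703.

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta. Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps. \emph{Comment. Math. Helv.} 93 (2018).

\bibitem{DSV} G. De Philippis, L. Spolaor, B. Velichkov. (Quasi-)conformal methods in two-dimensional free boundary problems. arXiv:2110.14075.

\bibitem{Dyn} E.~M. Dyn'kin. The pseudoanalytic extension. \emph{J. Anal. Math.} 60 (1993).

\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton. Free boundary regularity for almost every solution to the Signorini problem. \emph{Arch. Ration. Mech. Anal.} 240 (2021).

\bibitem{FSV} L. Ferreri, L. Spolaor, B. Velichkov. On the boundary branching set of the one-phase problem. arXiv:2407.15230.

\bibitem{FSV2} L. Ferreri, L. Spolaor, B. Velichkov. On the fine structure of the solutions to nonlinear thin two-membrane problems in 2D. arXiv:2405.05799.

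\bibitem{FSV3} L. Ferreri, L. Spolaor, B. Velichkov. Fine structure of the two-phase Bernoulli free boundaries in 2D. arXiv:2604.23843.

\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra. Generic regularity of free boundaries for the obstacle problem. \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{FGS} M. Focardi, M.~S. Gelli, E. Spadaro. Monotonicity formulas for obstacle problems with Lipschitz coefficients. \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{FS1} M. Focardi, E. Spadaro. On the measure and the structure of the free boundary of the lower dimensional obstacle problem. \emph{Arch. Ration. Mech. Anal.} 230 (2018), with a correction in the same volume.

\bibitem{FS2} M. Focardi, E. Spadaro. The local structure of the free boundary in the fractional obstacle problem. \emph{Adv. Calc. Var.} 15 (2022).

\bibitem{GL} N. Garofalo, F.-H. Lin. Unique continuation for elliptic operators: a geometric-variational approach. \emph{Comm. Pure Appl. Math.} 40 (1987).

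\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. 2nd ed., Springer, 1990.

\bibitem{KN} D. Kinderlehrer, L. Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 4 (1977).

\bibitem{LP} A. Logunov, H. Papazov. An elliptic adaptation of ideas of Carleman and Domar from complex analysis related to Levinson's log log theorem. arXiv:2012.07169.

\bibitem{Mis} M. Mi\'skiewicz. Discrete Reifenberg-type theorem. \emph{Ann. Acad. Sci. Fenn. Math.} 43 (2018); arXiv:1612.02461.

\bibitem{NV} A. Naber, D. Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. \emph{Ann. of Math.} 185 (2017).

\bibitem{RSW} J.-P. Rolin, P. Speissegger, A.~J. Wilkie. Quasianalytic Denjoy--Carleman classes and o-minimality. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{TP} On the branching set in the two-phase Bernoulli problem. Preprint, arXiv:2612.30270.

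\end{thebibliography}

\end{document}
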